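\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\om}{\omega}
\newcommand{\bom}{\bar\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{{\mathcal L}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Intermittency in the inviscid limit]
{Large deviations and intermittency for the 2D Navier--Stokes equations with friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stationary vorticity of the two-dimensional Navier--Stokes equations with
linear friction and a smooth white-in-time force is intermittent in the inviscid limit.
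For every positive friction coefficient, the vorticity is bounded in probability in a H\"older
space, uniformly in the viscosity $\nu$. Suppose that the force acts on the lowest Fourier shell
and on at least one more wave vector, and let $\kappa>2$. Then for every $h\in(0,1]$, an increment
at a small scale $r\geq\nu^{1/\kappa}$ exceeds $r^h$ with probability at least $r^{C/h}$.
Hence the exponent of the structure function of order $p$ is at most $C\sqrt p$, and all flatness
factors of high enough order diverge. The proof rests on a large deviation lower bound for a
stochastic control equation, which is uniform in the viscosity and holds on arbitrarily long
time intervals.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Two-dimensional flows in the laboratory and in the atmosphere lose energy by friction on a
substrate. The usual model for them is the Navier--Stokes equation with a linear (Ekman) damping
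$\gamma>0$ and a smooth random force. In terms of the vorticity $\om$ of the velocity $u$, it reads
\begin{equation}\label{NS}
d\om+\big[u\cdot\nabla\om+\gamma\om-\nu\Delta\om\big]\,dt=dW .
\end{equation}
When the viscosity $\nu$ is small, the stationary state is described by the structure functions
$S_p(r)$, which are the moments of the increments of $\om$ at a scale $r$ with
$\sqrt\nu\ll r\ll1$. If the field is self-similar, the flatness factors $S_q/S_p^{q/p}$ stay
bounded as $r\to0$. When they diverge, the field is called intermittent \cite{Frisch}.

Intermittency for \eqref{NS} was predicted in 2000 by D.~Bernard \cite{Bernard} and by K.~Nam,
E.~Ott, T.~Antonsen and P.~Guzdar \cite{NOAG}, after the work of M.~Chertkov \cite{Chertkov} on
passive scalars with a finite lifetime. It was observed numerically by G.~Boffetta, A.~Celani,
S.~Musacchio and M.~Vergassola \cite{BCMV}. The heuristic argument treats the small scales of $\om$
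as a passive scalar. It gives an energy spectrum steeper than $k^{-3}$, and
$S_p(r)\approx r^{\zeta_p}$ with
\begin{equation}\label{heur}
\zeta_p=\min\Big\{p,\ \inf_{\lambda>0}\frac{\mathcal G(\lambda)+p\gamma}{\lambda}\Big\},
\end{equation}
where $\mathcal G$ is the Cram\'er function of the finite-time Lyapunov exponent of the flow.
If $\mathcal G$ grows quadratically, then $\zeta_p$ grows like $\sqrt p$.

Much less has been proved. P.~Constantin and F.~Ramos \cite{CR} showed for a deterministic force,
and H.~Bessaih and B.~Ferrario \cite{BF14} for a random one, that the viscous dissipation of
enstrophy vanishes with $\nu$. In \cite{BF20}, an invariant measure of the damped Euler equation is
constructed on bounded vorticities. J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith \cite{BBP}
established Lagrangian chaos for the stochastic Navier--Stokes equations at a fixed viscosity.
For the Burgers equation, where shocks are the cause, intermittency is a theorem; see
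A.~Boritchev \cite{Bor}. To our knowledge, neither intermittency nor a H\"older bound uniform in
$\nu$ was known for \eqref{NS} with an arbitrary friction coefficient.

We prove both, on the square torus. Theorem \ref{holder} gives an exponent $\alpha>0$ such that the
stationary vorticity is bounded in probability in $C^\alpha$, uniformly in $\nu$. Thus a typical
increment is $O(r^\alpha)$, and the spectrum of almost every realization is steeper than $k^{-3}$.
Theorem \ref{main} shows that much rougher increments are nevertheless only polynomially rare:
for every $h\in(0,1]$, an increment exceeds $r^h$ with probability at least $r^{C/h}$.
This holds down to any power of $\nu$ above the dissipative scale $\sqrt\nu$, and forcing six real
Fourier modes is enough. It follows that
\[
S_p(r)\geq r^{C\sqrt p},\qquad\text{and}\qquad S_q(r)/S_p(r)^{q/p}\to\infty\quad\text{as } r\to0
\]
for every large $q$ and every $p\in[1,q)$. So no self-similar scaling can hold, and the exponents
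obey an upper bound of the predicted order $\sqrt p$. We do not prove the exact formula
\eqref{heur}, nor any lower bound on $\zeta_p$. The order $q$ beyond which the flatness diverges is
not explicit, so that we make no claim about $S_4/S_2^2$.

The viewpoint of shifting the noise comes from the large deviation principle of H.~Bessaih and A.~Millet \cite{BM09} for
shell models with vanishing viscosity and noise, later extended to the Navier--Stokes equations in
\cite{BM12,BL}. They shift the noise by a control. They bound the resulting stochastic control
equation uniformly in $\nu$, using that the nonlinearity conserves both energy and enstrophy.
Then they compare it with the controlled inviscid equation in a norm weaker than that of the bounds.
Rare events of \eqref{NS} lie in a similar regime because a field of large amplitude $\lambda$, once
rescaled, has viscosity $\nu/\lambda$ and noise intensity $\lambda^{-3/2}$. However, to reach the
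scale $r$ we need a time of order $\lambda^{-1}\log(1/r)$, whereas \cite{BM09} works on a fixed
interval. Our argument is a direct quantitative one. We show that the
velocity stays $C^1$ close to a cellular flow of amplitude $\lambda$ during a time $T$ with
probability at least $e^{-C\lambda^2T}$. A saddle point of that flow then compresses an oscillation
of the vorticity faster than friction can erase it.

Several other ideas are borrowed. The combination of enstrophy and energy is Arnold's stability
functional, used for a forced flow by C.~Marchioro \cite{Mar}. Saddle points of cellular flows were
used by S.~Denisov \cite{Den} and A.~Zlato\v s \cite{Zla} to make the vorticity gradient grow in the
Euler equation. The two-point maximum principle is that of A.~Kiselev, F.~Nazarov and A.~Volberg
\cite{KNV}, and the random partition of time in Section \ref{s3} is of the type used in \cite{CLL}.
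The generation of unforced modes follows A.~Agrachev and A.~Sarychev \cite{AS}; see also
\cite{GHM,HM}.

Section \ref{s2} describes the model and gives two deterministic estimates. Section \ref{s3}
contains the H\"older bound. In Section \ref{s4} we study the control equation and prove
intermittency.

Constants $C$ and $c$ are positive and may vary from line to line. They may depend on $\gamma$ and
on the law of $W$, but never on $\nu$.

\section{Description of the model}\label{s2}

\subsection{The vorticity equation}
Let $\TT^2=\RR^2/2\pi\ZZ^2$. Scalar fields on $\TT^2$ have zero mean and are viewed as periodic
functions on $\RR^2$. We write $\|\cdot\|_p$ for the $L^p$ norm and $(\cdot,\cdot)$ for the $L^2$
product, and matrices carry the operator norm. The velocity is
\[
u=K\om:=\nabla^\perp\Delta^{-1}\om,\qquad \nabla^\perp=(-\partial_2,\partial_1).
\]
For a smooth $f$ and a smooth divergence-free field $v$,
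\begin{equation}\label{orth}
(v\cdot\nabla f,f)=0,\qquad Kf\cdot\nabla\Delta^{-1}f=0 .
\end{equation}
These identities yield the conservation of enstrophy and energy.

Set $L(r)=\log(e+1/r)$. For $0<\beta\leq\frac12$ and $0\leq\delta\leq2$, let
\[
[f]_\beta=\sup_{x\neq y}\frac{|f(x)-f(y)|}{|x-y|^\beta},\qquad
\langle f\rangle_\delta=\sup_{x\neq y}|f(x)-f(y)|\,L(|x-y|)^\delta .
\]
The diameter of $\TT^2$ is less than $5$, so both suprema may be restricted to $|x-y|\leq5$.
Hence for $\beta\leq\beta'\leq\frac12$,
\[
\|f\|_\infty\leq3[f]_\beta,\qquad [f]_\beta\leq3[f]_{\beta'},\qquad
\langle f\rangle_\delta\leq C[f]_{1/2}.
\]

\subsection{The random force}
Let $\ZZ^2_*=\ZZ^2\setminus\{0\}$. If $k_1>0$, or if $k_1=0$ and $k_2>0$, set $e_k=\cos(k\cdot x)$
and $e_{-k}=\sin(k\cdot x)$. Given independent two-sided standard Brownian motions $w_k$, let
\[
W(t)=\sum_{k\in\ZZ^2_*}b_k\,w_k(t)\,e_k .
\]
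We use two assumptions on the coefficients.
\smallskip

\noindent\textbf{Condition (C1):} {\it $b_k=b_{-k}\geq0$, and $\sum_k|k|^mb_k<\infty$ for every $m$.}
\smallskip

\noindent\textbf{Condition (C2):} {\it $b_k>0$ for all $k$ with $|k|=1$, and for at least one $k$
with $|k|>1$.}
\smallskip

Fix $\gamma>0$ and let $\nu\in(0,1]$. We recall some classical facts, whose proofs are not affected
by the damping; see \cite[Chapter 2]{KS}. Under {\bf (C1)}, equation \eqref{NS} is well posed and
defines a Markov process. If the initial condition is smooth, then $\om-W$ is of class $C^1$ in time
with values in every Sobolev space. Stationary measures exist and are carried by $C^\infty(\TT^2)$.
For each $\nu$ we fix one of them, $\mu_\nu$. A stationary solution is a solution
$(\om(t),t\in\RR)$ such that each $\om(t)$ has law $\mu_\nu$ and is independent of the increments of
the $w_k$ after time $t$.

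\begin{remark}
{\rm The second half of {\bf (C2)} is necessary for intermittency. If only the modes $|k|=1$ are
forced, then $(\om,\om+\Delta^{-1}\om)$ decays exponentially by \eqref{orth}. The stationary
solution is then a Gaussian combination of these four modes.}
\end{remark}

\subsection{Two deterministic estimates}
\begin{lemma}\label{BS}
There is a constant $C_0$ such that for every smooth $\om$, for $u=K\om$, $0\leq\delta\leq\frac12$,
$0<\beta\leq\frac12$ and $r=|x-y|$,
\begin{gather}
|u(x)-u(y)|\leq C_0\,r\,L(r)^{1-\delta}\langle\om\rangle_\delta,\label{BS1}\\
\|\nabla u\|_\infty\leq C_0\min\big\{\langle\om\rangle_2,\ \beta^{-1}[\om]_\beta\big\},\qquad
\|u\|_\infty+[u]_{1/2}\leq C_0\|\om\|_4 .\label{BS2}
\end{gather}
\end{lemma}
\begin{proof}
For $j\geq0$, let $o_j$ be the supremum of $|\om(x)-\om(y)|$ over $|x-y|\leq2^{-j}$. The
Littlewood--Paley block of $\om$ at frequency $2^j$ is bounded by $Co_j$. Hence the corresponding
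block $u_j$ of $u$ satisfies $2^j\|u_j\|_\infty+\|\nabla u_j\|_\infty\leq Co_j$. Since $o_j$ is
nonincreasing,
\[
|u(x)-u(y)|\leq C\sum_{j\geq0}\min(r,2^{-j})\,o_j\leq Cr\sum_{0\leq j\leq\log_2^+(1/r)}o_j .
\]
Now use $o_j\leq C(1+j)^{-\delta}\langle\om\rangle_\delta$, valid for $0\le\delta\le2$, or
$o_j\leq2^{-j\beta}[\om]_\beta$. This gives all the claims but the last one, which follows from the
Calder\'on--Zygmund and Morrey inequalities.
\end{proof}

\begin{lemma}\label{twopoint}
Let $u$, $f$ and $\rho$ be continuous in time with values in $C^\infty$, and suppose that
\begin{equation}\label{transp}
\partial_t\rho+u\cdot\nabla\rho+\gamma\rho-\nu\Delta\rho=f .
\end{equation}
Let $0<\beta\leq\frac12$ and $0<\delta\leq2$. The norms below are locally Lipschitz in time, and for
almost every $t$,
\begin{align}
\tfrac{d}{dt}\|\rho\|_\infty&\leq-\gamma\|\rho\|_\infty+\|f\|_\infty,\label{mp0}\\
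\tfrac{d}{dt}[\rho]_\beta&\leq\big(\beta\|\nabla u\|_\infty-\gamma\big)[\rho]_\beta+C[f]_{1/2},\label{mp1}\\
\tfrac{d}{dt}\langle\rho\rangle_\delta&\leq
\Big(\frac{\delta\,|u(x)-u(y)|}{r\,L(r)}-\gamma\Big)\langle\rho\rangle_\delta+C[f]_{1/2}.\label{mp2}
\end{align}
In \eqref{mp2}, $(x,y)$ is a pair at which $\langle\rho(t)\rangle_\delta$ is attained and $r=|x-y|$.
The constant $C$ is absolute.
\end{lemma}
\begin{proof}
Inequality \eqref{mp0} is the usual maximum principle. Let $m(r)$ be $r^\beta$ or $L(r)^{-\delta}$,
and let $D(t)$ be the corresponding seminorm of $\rho(t)$. It is locally Lipschitz because $\rho$ is
$C^1$ in time. Consider a time at which $D$ is differentiable. If $D(t)=0$, then $D'(t)=0$.
Otherwise, since $\rho(t)$ is smooth and periodic, there are points $x\neq y$ with
$\rho(x)-\rho(y)=D\,m(r)$. At such a maximum,
\[
D'\,m(r)=\partial_t\rho(x)-\partial_t\rho(y),\qquad
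\nabla\rho(x)=\nabla\rho(y)=D\,m'(r)\frac{x-y}{r}.
\]
Translating $x$ and $y$ together shows that $\Delta\rho(x)\leq\Delta\rho(y)$. Therefore
\[
D'\leq\Big(\frac{m'(r)}{m(r)}|u(x)-u(y)|-\gamma\Big)D+C[f]_{1/2}.
\]
Finally, $m'/m=\beta/r$ in the first case and $m'/m\leq\delta/(rL(r))$ in the second.
\end{proof}

\section{A priori bounds uniform in the viscosity}\label{s3}

The standard estimates for \eqref{NS} keep a H\"older norm bounded only when friction dominates the
strain. We remove this restriction by gaining regularity in stages. A weak logarithmic modulus of
continuity reduces the strain at small scales, and this in turn improves the modulus.

\begin{theorem}\label{holder}
Suppose that {\bf (C1)} holds. There exist $\alpha\in(0,\frac12]$ and an almost surely finite
function $R$ of the path $W$, both independent of $\nu$, such that for $\nu\in(0,1]$ every
stationary solution satisfies
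\[
[\om(0)]_\alpha\leq R\quad\text{a.s.}
\]
Furthermore, for every $\theta>0$,
$\ \sup_{0<\nu\leq1}\EE\big(\|\nabla u(0)\|_\infty+e^{\theta\|\om(0)\|_\infty}\big)<\infty$.
\end{theorem}
\begin{proof}
\textbf{Step 1: Removal of the noise.}
Let $\eta\in(0,1]$ be a small constant. We divide each interval $[n,n+1]$, $n\in\ZZ$, as follows.
Set $t_0=n$, and let $t_{i+1}$ be the minimum of $n+1$ and of the first time $t>t_i$ at which
$\|W(t)-W(t_i)\|_{C^3}=\eta$. Let $N_n\geq1$ be the number of subintervals. The variables $N_n$ are
independent and have the same law. If $\tau>0$ is the first time at which $\|W\|_{C^3}=\eta$, the
strong Markov property gives
\[
\PP(N_0>j)\leq e^{s}\big(\EE e^{-s\tau}\big)^j\qquad\text{for all } s>0 .
\]
Since $\EE e^{-s\tau}\to0$ as $s\to\infty$, all exponential moments of $N_0$ are finite.

Set $z(t)=W(t)-W(t_i)$ on $[t_i,t_{i+1})$ and $\rho=\om-z$. Then $\|z\|_{C^3}\leq\eta$,
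$\rho(n)=\om(n)$, and the jumps of $\rho$ are at most $\eta$ in $C^3$. Between the jumps, $\rho$
solves \eqref{transp} with $f=-u\cdot\nabla z-\gamma z+\nu\Delta z$. By \eqref{BS2}, we may fix
$\eta$ so small that
\begin{equation}\label{fbound}
\|f\|_\infty+[f]_{1/2}\leq\tfrac\gamma2\big(1+\|\rho\|_\infty\big).
\end{equation}

We will use the following observation four times. Let $D$ be one of the norms of $\rho$ in Lemma
\ref{twopoint}. Let $a_n\geq0$ and $F_n\geq N_n$ be stationary sequences, each given by a fixed
function of $(N_{n-j})_{j\geq0}$, with $\EE a_0<\gamma$. Suppose that $D'\leq(a_n-\gamma)D+F_n$
between the jumps in $(n,n+1)$. Then almost surely
\begin{equation}\label{iter}
\sup_{[n,n+1]}D\leq C\sum_{j\geq0}F_{n-j}\exp\big(a_{n-j}+\dots+a_n-\gamma j\big).
\end{equation}
Indeed, Gronwall's lemma gives
\[
D(n+1)\leq e^{a_n-\gamma}D(n)+Ce^{a_n}F_n,\qquad \sup_{[n,n+1]}D\leq e^{a_n}\big(D(n)+CF_n\big).
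\]
Iterating $j$ times leaves a remainder $D(n-j)\exp(a_{n-j}+\dots+a_n-\gamma j)$. Its first factor is
finite and has a law independent of $j$. Its second factor tends to $0$ by the ergodic theorem.
So the remainder tends to $0$ in probability, and \eqref{iter} follows.
\smallskip

\noindent\textbf{Step 2: The uniform norm.}
By \eqref{mp0} and \eqref{fbound}, we may apply \eqref{iter} to $\|\rho\|_\infty$ with
$a_n=\gamma/2$ and $F_n=CN_n$. Thus on $[n,n+1]$,
\[
N_n+\|\om\|_\infty+\|\rho\|_\infty+[f]_{1/2}\leq G_n:=C\sum_{j\geq0}e^{-\gamma j/2}N_{n-j}.
\]
The sum $G_1+\dots+G_m$ equals $\sum_ic_iN_i$, where $0\leq c_i\leq C$ and $\sum_ic_i\leq Cm$.
The function $s\mapsto\log\EE e^{sN_0}$ is convex and vanishes at $0$. Hence for every $\theta>0$,
\begin{equation}\label{expG}
\EE\exp\big(\theta(G_1+\dots+G_m)\big)\leq e^{C(\theta)m},\qquad m\geq1 .
\end{equation}

\noindent\textbf{Step 3: A logarithmic modulus.}
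Let $0<\delta\leq\frac12$. Inequality \eqref{BS1} with exponent $0$ gives
$|u(x)-u(y)|\leq2C_0rL(r)G_n$. By \eqref{mp2},
\[
\tfrac{d}{dt}\langle\rho\rangle_\delta\leq(2C_0\delta G_n-\gamma)\langle\rho\rangle_\delta+CG_n .
\]
If $2C_0\delta\,\EE G_0<\gamma$, then \eqref{iter} shows that on $[n,n+1]$,
\[
G_n+\langle\om\rangle_\delta\leq H_n:=C\sum_{j\geq0}G_{n-j}
\exp\big(2C_0\delta(G_{n-j}+\dots+G_n)-\gamma j\big).
\]
By H\"older's inequality and \eqref{expG}, the norm in $L^{3/\delta}(\PP)$ of the $j$-th term is at
most
\[
\big(\EE G_0^{6/\delta}\big)^{\delta/6}\exp\Big(\frac{\delta}{6}\,C(12C_0)\,(j+1)-\gamma j\Big).
\]
The constant $C(12C_0)$ does not depend on $\delta$. We can therefore fix $\delta$ so small that
$\EE H_0^{3/\delta}<\infty$.
\smallskip

\noindent\textbf{Step 4: The velocity is Lipschitz.}
Let $D=\langle\rho\rangle_2$. By \eqref{mp2}, and by \eqref{BS1} with the exponent $\delta$ just
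chosen,
\[
D'\leq\big(2C_0H_nL(r)^{-\delta}-\gamma\big)D+CG_n ,
\]
where $r$ is the distance between two points at which $D$ is attained. If
$2C_0H_nL(r)^{-\delta}>\gamma/2$, then $L(r)\leq CH_n^{1/\delta}$, and so
\[
D\leq2\|\rho\|_\infty L(r)^2\leq CH_n^{1+2/\delta}.
\]
Recall that $L\geq1$, $H_n\geq1$ and $2+2/\delta\leq3/\delta$. In all cases we obtain
$D'\leq-\frac\gamma2D+CH_n^{3/\delta}$. Then \eqref{iter} and \eqref{BS2} give on $[n,n+1]$
\[
\|\nabla u\|_\infty\leq\Lambda_n:=C\sum_{j\geq0}e^{-\gamma j/2}H_{n-j}^{3/\delta},
\qquad\text{with}\quad \EE\Lambda_0<\infty .
\]

\noindent\textbf{Step 5: The H\"older norm.}
Choose $\alpha\in(0,\frac12]$ such that $\alpha\,\EE\Lambda_0<\gamma$. By \eqref{mp1} and
\eqref{iter},
\[
[\om(0)]_\alpha\leq R:=C\sum_{j\geq0}G_{-j}
\exp\big(\alpha(\Lambda_{-j}+\dots+\Lambda_0)-\gamma j\big).
\]
By the ergodic theorem, $G_{-j}=o(j)$ and the exponential factor decays geometrically. So $R$ is
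finite almost surely. None of $G_n$, $\Lambda_n$ and $R$ depends on $\nu$, and the moment bounds
follow from Steps 2 and 4.
\end{proof}

\section{Large deviations and intermittency}\label{s4}

Let $\om$, $x$ and $\ell$ be independent, where $\om$ has law $\mu_\nu$, $x$ is uniform on $\TT^2$,
and $\ell$ is uniform in the disc $\{|\ell|\leq r\}$. The increment at scale $r$ and the structure
functions are
\[
I^\nu_r=|\om(x+\ell)-\om(x)|,\qquad S_p^\nu(r)=\EE\big[(I^\nu_r)^p\big].
\]
They are finite by Theorem \ref{holder}. Our main result is the following.

\begin{theorem}\label{main}
Suppose that {\bf (C1)} and {\bf (C2)} hold, and let $\kappa>2$. There is a constant $C_\kappa$ such
that for every $h\in(0,1]$ and some $r_h>0$,
\begin{equation}\label{tail}
\PP\big(I^\nu_r\geq r^h\big)\geq r^{C_\kappa/h}\qquad\text{for } 0<r\leq r_h\text{ and }
0<\nu\leq r^\kappa .
\end{equation}
\end{theorem}

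\begin{cor}\label{interm}
Under the same assumptions, let $C_*=C_\kappa+1$ and let $\alpha$ be given by Theorem \ref{holder}.

{\rm(i)} For every $p\geq1$ and all small enough $r$, one has $S_p^\nu(r)\geq r^{C_*\sqrt p}$ for
$0<\nu\leq r^\kappa$.

{\rm(ii)} For $q\geq(4C_*/\alpha)^2$ and $1\leq p<q$,
\[
\lim_{r\to0}\ \inf_{0<\nu\leq r^\kappa}\ \frac{S_q^\nu(r)}{S_p^\nu(r)^{q/p}}=+\infty .
\]

{\rm(iii)} The family $(\mu_\nu)$ is tight in $C(\TT^2)$. Every limit point $\mu_0$ as $\nu\to0$ is
carried by $C^\alpha$, and its increments satisfy \eqref{tail}, {\rm(i)} and {\rm(ii)}. In particular,
$\int[\om]_s^p\,d\mu_0=\infty$ whenever $0<s\leq\frac12$ and $p>(C_*/s)^2$.
\end{cor}
\begin{proof}
For (i), note that $S_p^\nu(r)\geq r^{ph+C_\kappa/h}$ and take $h=p^{-1/2}$. For (ii), split
according to whether $I_r^\nu\leq r^{\alpha/2}$. Theorem \ref{holder} and H\"older's inequality give
\[
S_p^\nu(r)^{1/p}\leq r^{\alpha/2}+S_q^\nu(r)^{1/q}\ \PP\big(R\geq r^{-\alpha/2}\big)^{\frac1p-\frac1q}.
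\]
The probability tends to $0$, while $S_q^\nu(r)^{1/q}\geq r^{\alpha/4}$ by (i). This proves (ii).

Tightness follows from Theorem \ref{holder}. The sets $\{[\om]_\alpha\leq a\}$ and
$\{|\om(x+\ell)-\om(x)|\geq r^h\}$ are closed. Hence the bound in law on $[\om]_\alpha$ and
\eqref{tail} pass to $\mu_0$, and (i) and (ii) follow as above. The last claim comes from
$S_p^0(r)\leq r^{ps}\int[\om]_s^p\,d\mu_0$.
\end{proof}

The proof of Theorem \ref{main} uses two propositions. The first keeps the solution near a cellular
flow for a long time. The second brings it there with a probability that is uniform in $\nu$.
We begin with a small ball estimate, which is essentially known \cite{CL}. For a function $w$ on
$[0,\infty)$, set $w^{(0)}=w$ and $w^{(j+1)}(t)=\int_0^tw^{(j)}(s)\,ds$.

\begin{lemma}\label{smallball}
There is a constant $c_1$ such that for a standard Brownian motion $w$ and all $\sigma,T>0$,
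\[
\PP\big(|w^{(j)}(t)|\leq\sigma^{2j+1}\ \text{ for } j=0,1,2 \text{ and } t\in[0,T]\big)
\geq e^{-c_1T/\sigma^2}.
\]
\end{lemma}
\begin{proof}
By scaling we may take $\sigma=1$. For $T\leq1$ the event is $\{\sup_{[0,T]}|w|\leq1\}$. Its
probability is at least $\max(1-T,c)$, which suffices.

For $T\geq1$, consider the Markov process $\Xi=(w^{(0)},w^{(1)},w^{(2)})$ started at a point
$\xi\in[-a,a]^3$. Let $P$ be the polynomial of degree at most $5$ such that $(P'',P',P)$ equals $\xi$
at time $0$ and vanishes at time $1$. Its coefficients are bounded by $Ca$. By the Cameron--Martin
formula, $\sup_{[0,1]}|w^{(0)}-P''|\leq a$ with probability at least $c(a)>0$, uniformly in $\xi$.
On this event, $\Xi$ stays in $[-Ca,Ca]^3$ during $[0,1]$ and $\Xi(1)\in[-a,a]^3$. Fix $a$ such that
$Ca\leq1$. The Markov property gives the lower bound $c(a)^{\lceil T\rceil}$.
\end{proof}

The cellular flow is
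\[
\bom=\cos x_2-\cos x_1,\qquad \bar u=K\bom=(-\sin x_2,\,-\sin x_1).
\]
It satisfies $\Delta\bom=-\bom$, $\bar u\cdot\nabla\bom=0$ and $\|\nabla\bar u\|_\infty=1$.
Given $\lambda>0$, we shift the noise by setting
\[
Y_0(t)=W(t)-(\gamma+\nu)\lambda\,t\,\bom .
\]
Then \eqref{NS} becomes the stochastic control equation
\begin{equation}\label{control}
d\om+\big[u\cdot\nabla\om+\gamma\om-\nu\Delta\om\big]\,dt=(\gamma+\nu)\lambda\bom\,dt+dY_0 ,
\end{equation}
which has the steady solution $\lambda\bom$ when $Y_0=0$.

\begin{prop}\label{tube}
Suppose that {\bf (C1)} and {\bf (C2)} hold. For every $\eta_1\in(0,1)$ there exist $\eps\in(0,1)$
and $C_1$ with the following property. Let $\lambda\geq1+\gamma$, $\beta=\gamma/(4\lambda)$, $T>0$
and $\nu\in(0,1]$. There is an event $E$, depending only on the $w_k(t)$ for $t\in[0,T]$, such that
\[
\PP(E)\geq e^{-C_1\lambda^2T}.
\]
On $E$, every smooth solution with $[\om(0)-\lambda\bom]_\beta\leq\eps^2\lambda^{-2}$ satisfies for
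$t\in[0,T]$
\begin{equation}\label{tubeest}
\|u(t)-\lambda\bar u\|_{C^1}\leq\eta_1\lambda,\qquad [\om(t)]_\beta\leq C_1\lambda,\qquad
\|Y_0(t)\|_{C^3}\leq C_1 .
\end{equation}
\end{prop}
\begin{proof}
Set $\sigma=\eps/\lambda$. In this proof the constants $C$ do not depend on $\eps$, $\lambda$ or $T$.
\smallskip

\noindent\textbf{Step 1: The event.}
Write $Y_0=\sum_kb_k\tilde w_ke_k$, where $\tilde w_k=w_k$ except for the two modes of $\bom$. For
these two modes, {\bf (C2)} shows that $\tilde w_k$ is $w_k$ plus a drift of size at most $C\lambda$.
Let $E$ be the event
\[
|\tilde w_k^{(j)}(t)|\leq(\sigma|k|^2)^{2j+1}\qquad\text{for all } k\in\ZZ^2_*,\ j=0,1,2,\ t\in[0,T].
\]
The corresponding set of paths is symmetric. By the Cameron--Martin formula and Jensen's inequality,
the drift therefore lowers its probability by a factor of at most $e^{C\lambda^2T}$. Since
$\sum_k|k|^{-4}<\infty$, Lemma \ref{smallball} yields
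\[
\PP(E)\geq\exp\big(-C\eps^{-2}\lambda^2T\big).
\]
Let $Y_j=Y_0^{(j)}$. By {\bf (C1)}, on $E$ we have $\|Y_j(t)\|_{C^7}\leq C\sigma^{2j+1}$ for
$j=0,1,2$ and $t\leq T$. From now on we work on $E$.
\smallskip

\noindent\textbf{Step 2: An approximate solution.}
Since $\bar u=-\nabla^\perp\bom$, we have $Kf\cdot\nabla\bom=\bar u\cdot\nabla\Delta^{-1}f$. Hence
the linearization of \eqref{control} at $\lambda\bom$ is
\[
\cL f=-\lambda\,\bar u\cdot\nabla(f+\Delta^{-1}f)-\gamma f+\nu\Delta f ,
\]
and $\|\cL f\|_{C^m}\leq C\lambda\|f\|_{C^{m+2}}$ for $m\leq5$. Set
\[
z=Y_0+\cL Y_1+\cL^2Y_2,\qquad \rho=\om-\lambda\bom-z .
\]
Then $z(0)=0$ and $dz=(\cL z-\cL^3Y_2)\,dt+dY_0$. Therefore
\begin{equation}\label{rho}
\partial_t\rho=\cL\rho-K\rho\cdot\nabla\rho-Kz\cdot\nabla\rho-K\rho\cdot\nabla z+\mathcal R,
\qquad \mathcal R=\cL^3Y_2-Kz\cdot\nabla z .
\end{equation}
Since $\lambda\sigma\leq1$,
\[
\|z\|_{C^2}\leq C\sigma,\qquad \|\mathcal R\|_{C^1}\leq C(\lambda^3\sigma^5+\sigma^2)\leq C\sigma^2 .
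\]

\noindent\textbf{Step 3: The estimate in $L^2$.}
Write $\rho=\phi+\theta$, where $\phi$ is the projection of $\rho$ on the modes $|k|=1$. Set
\[
\Theta=\rho+\Delta^{-1}\rho,\qquad U=\|\phi\|_2,\qquad V=(\rho,\Theta)^{1/2}.
\]
The multiplier $1-|k|^{-2}$ vanishes for $|k|=1$ and lies in $[\frac12,1]$ otherwise. Thus
$\|\Theta\|_2\leq V$ and $\|\theta\|_2\leq\sqrt2\,V$.

By \eqref{orth} we have $K\rho\cdot\nabla\rho=K\rho\cdot\nabla\Theta$. So both this term and the large
term $\lambda\bar u\cdot\nabla\Theta$ are orthogonal to $\Theta$. Also $(\Delta\rho,\Theta)\leq0$ and
\[
(Kz\cdot\nabla\rho,\Theta)=-(Kz\cdot\nabla\Delta^{-1}\rho,\Theta).
\]
Testing \eqref{rho} against $\Theta$ therefore gives
\[
V'\leq-\gamma V+C\sigma\|\rho\|_2+C\sigma^2 .
\]
Next we test \eqref{rho} against $\phi$ and move the derivatives onto $\phi$. As long as
$\|\rho\|_2\leq1$, we find
\[
U'\leq-\gamma U+C\lambda V+C\sigma\|\rho\|_2+C\sigma^2 .
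\]
Let $Z=V+c_2U/\lambda$ with $0<c_2\leq1$. Then $\sigma\|\rho\|_2\leq C\eps Z/c_2$, so that
\[
Z'\leq\big(Cc_2+C\eps/c_2-\gamma\big)Z+C\sigma^2 .
\]
Fix $c_2$ small, and then take $\eps$ small, so that $Z'\leq-\frac\gamma2Z+C\sigma^2$. By assumption
$Z(0)\leq C\sigma^2$, and hence $Z\leq C\sigma^2$. This implies $\|\rho\|_2\leq C\eps^2<1$ for small
$\eps$, so the estimate holds on the whole of $[0,T]$. We have proved that
\begin{equation}\label{L2}
\|\theta\|_2\leq C\sigma^2,\qquad \|\phi\|_2\leq C\lambda\sigma^2 .
\end{equation}

\noindent\textbf{Step 4: The estimate in $C^\beta$.}
Equation \eqref{rho} is \eqref{transp} with $f=-K\rho\cdot\nabla(\lambda\bom+z)+\mathcal R$.
By \eqref{L2},
\[
\|\rho\|_4\leq C\|\phi\|_2+\|\theta\|_2^{1/2}\|\theta\|_\infty^{1/2}
\leq C\lambda\sigma^2+C\sigma[\rho]_\beta^{1/2}.
\]
Hence \eqref{BS2} gives
\[
[f]_{1/2}\leq C\lambda\|\rho\|_4+C\sigma^2\leq C\eps^2+C\eps[\rho]_\beta^{1/2}.
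\]
As long as $\|\nabla u\|_\infty\leq2\lambda$, we have $\beta\|\nabla u\|_\infty\leq\gamma/2$. Then
\eqref{mp1} and Young's inequality give
\[
\tfrac{d}{dt}[\rho]_\beta\leq-\tfrac\gamma4[\rho]_\beta+C\eps^2 ,
\]
and so $[\rho]_\beta\leq C\eps^2$. By \eqref{BS2} again,
\[
\|u-\lambda\bar u\|_{C^1}\leq C\sigma+C\beta^{-1}[\rho]_\beta\leq C\eps\lambda .
\]
This last bound also holds at $t=0$. Choose $\eps$ such that $C\eps\leq\eta_1$. Then
$\|\nabla u\|_\infty$ never reaches $2\lambda$ on $[0,T]$, and \eqref{tubeest} follows.
\end{proof}

We turn to the preparation of the initial state. The next lemma describes the effect of the control
and of the nonlinearity over a very short time.

\begin{lemma}\label{short}
Let $0<\beta<\beta'\leq\frac12$ and $R_0>0$. Let $\xi$ and $\zeta$ be trigonometric polynomials, and
let $\tau=A^{-2}$ with $A\geq1$. Suppose that $\om(0)=A\xi+\rho_0$ is smooth, with
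$[\rho_0]_{\beta'}\leq R_0$, and that
\begin{equation}\label{kick}
\sup_{0\leq t\leq\tau}\|W(t)-t\zeta/\tau\|_{C^3}\leq1/A .
\end{equation}
Then $\big[\om(\tau)-\om(0)-\zeta+K\xi\cdot\nabla\xi\big]_\beta\to0$ as $A\to\infty$, uniformly in
$\nu$, $\rho_0$ and $W$.
\end{lemma}
\begin{proof}
Let $v=A\xi+W$ and $\rho=\om-v$. Then $\rho$ solves \eqref{transp} with
$f=-u\cdot\nabla v-\gamma v+\nu\Delta v$. By \eqref{BS2} and \eqref{mp1},
\[
\tfrac{d}{dt}[\rho]_{\beta'}\leq C\big(A+[\rho]_{\beta'}\big)^2 ,
\]
where $C$ may depend on $\xi$, $\zeta$ and $\beta'$. For large $A$ this gives
$[\rho]_{\beta'}\leq R_0+4C$ on $[0,\tau]$.

Consequently $\om=A\xi+O(1)$ and $u=AK\xi+O(1)$ in $L^\infty$. Writing
$u\cdot\nabla\om=\operatorname{div}(u\om)$, we get
\[
\partial_t\rho=-A^2K\xi\cdot\nabla\xi+O(A)\quad\text{in } H^{-2}.
\]
So $\rho(\tau)-\rho_0+K\xi\cdot\nabla\xi$ is $O(1/A)$ in $H^{-2}$ and is bounded in $C^{\beta'}$.
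The embedding $C^{\beta'}\subset C^\beta$ is compact, and hence this function tends to $0$ in
$C^\beta$. Finally, $W(\tau)=\zeta+O(1/A)$.
\end{proof}

\begin{prop}\label{support}
Suppose that {\bf (C1)} and {\bf (C2)} hold. For every $\beta\in(0,\alpha)$, every trigonometric
polynomial $\om^*$ and every $\varsigma>0$,
\[
\inf_{0<\nu\leq1}\mu_\nu\big([\om-\om^*]_\beta<\varsigma\big)>0 .
\]
\end{prop}
\begin{proof}
Call a trigonometric polynomial $\xi$ \emph{attainable} if the following holds. For all
$0<\beta<\beta'\leq\frac12$ and $R_0,\varsigma>0$, there exist $t,c>0$ such that
\[
\PP\big([\om(t)-\om(0)-\xi]_\beta<\varsigma\big)\geq c
\]
for every $\nu\in(0,1]$ and every smooth deterministic $\om(0)$ with $[\om(0)]_{\beta'}\leq R_0$.
By the Markov property, used with an intermediate exponent, a sum of two attainable polynomials is
attainable.
\smallskip

\noindent\textbf{Step 1: Every trigonometric polynomial is attainable.}
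If $\zeta$ is a combination of forced modes, the event \eqref{kick} has a positive probability, which
does not depend on $\nu$. Lemma \ref{short} with $\xi=0$ shows that $\zeta$ is attainable.

Suppose that all real multiples of $\xi$ are attainable. We claim that $-K\xi\cdot\nabla\xi$ is
attainable. Fix $\beta<\beta_1<\beta_2<\beta'$ and a small $\varsigma'\in(0,1)$. Use Lemma
\ref{short} with $\zeta=0$ to choose $A$ such that the error in $C^{\beta_1}$ is less than
$\varsigma'$ whenever $[\rho_0]_{\beta_2}\leq3R_0+1$. Then make three moves:
\begin{itemize}
\item add $A\xi$, with an error less than $\varsigma'$ in $C^{\beta_2}$;
\item wait for a time $A^{-2}$ on the event \eqref{kick} with $\zeta=0$;
\item add $-A\xi$, with an error less than $\varsigma'$ in $C^\beta$.
\end{itemize}
Each move has a conditional probability bounded from below, and the total error in $C^\beta$ is at
most $7\varsigma'$. This proves the claim.

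Let $\mathcal Z$ be the set of $k\in\ZZ^2_*$ such that every combination of $e_k$ and $e_{-k}$ is
attainable. Let $k,l\in\mathcal Z$, $s\in\RR$ and $\xi=s\cos(k\cdot x+a)+\cos(l\cdot x+b)$. Then
\[
-K\xi\cdot\nabla\xi=s\,(k^\perp\cdot l)\big(|k|^{-2}-|l|^{-2}\big)\sin(k\cdot x+a)\sin(l\cdot x+b).
\]
Varying $s$, $a$, $b$ and taking sums, we see that $k\pm l\in\mathcal Z$ whenever $|k|\neq|l|$ and
$k$, $l$ are not parallel. In particular, from a point $k\in\mathcal Z$ with $|k|>1$ we may take any
unit step that is not parallel to $k$. Such steps connect all the lattice points with $|k|>1$.
By {\bf (C2)}, $\mathcal Z=\ZZ^2_*$.
\smallskip

\noindent\textbf{Step 2: Conclusion.}
By Theorem \ref{holder}, there is $R_0$ such that $\mu_\nu([\om]_\alpha\leq R_0)\geq\frac12$ for all
$\nu$. Since $\beta<\alpha$, the set $\{[\om]_\alpha\leq R_0\}$ is covered by finitely many balls of
$C^\beta$ with radius $\varsigma/2$, centered at trigonometric polynomials $\phi_1,\dots,\phi_J$.
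For each $\nu$, the part of this set that lies in one of the balls, say the $i$-th, has mass at least
$1/(2J)$. By Step 1, the polynomial $\om^*-\phi_i$ is attained with accuracy $\varsigma/2$ and with
probability at least $c_i>0$. By stationarity, the measure in the statement is at least
$\min_ic_i/(2J)$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}:}\\
\textbf{Step 1: Choice of the parameters.}
Fix $\eta\in(0,\frac14)$ such that $(1+\eta)/(1-2\eta)<\kappa/2$. Use the orthonormal coordinates
\[
y_1=(x_1+x_2)/\sqrt2,\qquad y_2=(x_1-x_2)/\sqrt2 .
\]
In these coordinates, $\bar u$ vanishes at the origin and its linear part is $(-y_1,y_2)$. Choose
$d\in(0,1)$ such that $|\nabla\bar u-\nabla\bar u(0)|\leq\eta/2$ on the square
$Q=\{|y_1|\leq d,\ |y_2|\leq d\}$. Let $\eps$ and $C_1$ be given by Proposition \ref{tube} for
$\eta_1=\min(\eta/2,d/4)$. These choices, and the constants $C$ below, depend on $\kappa$ but not on
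$h$ or $r$.

Given $h\in(0,1]$, set
\[
\lambda=\frac{2+4\gamma/\alpha}{h},\qquad \beta=\frac{\gamma}{4\lambda},\qquad
\lambda_-=(1-2\eta)\lambda,\qquad \lambda_+=(1+\eta)\lambda .
\]
Then $\beta<\min(\alpha,\frac14)$, $\lambda_-\geq\lambda/2\geq1+\gamma$ and
$\gamma/\lambda_-\leq h/2$. For a large integer $M$, let
\[
\om^*=\lambda\bom+M^{-1/2}\sin\big(M(x_1+x_2)\big),\qquad
\mathcal O=\{[\om-\om^*]_\beta<\varsigma\}.
\]
We have $[\om^*-\lambda\bom]_\beta\leq CM^{\beta-1/2}$. Take $M$ large and then $\varsigma$ small,
both depending on $h$ but not on $r$, so that on $\mathcal O$
\[
[\om-\lambda\bom]_\beta\leq\eps^2\lambda^{-2},\qquad \|\om-\om^*\|_\infty\leq\tfrac18M^{-1/2}.
\]
Finally, define $T$ by $e^{-\lambda_-T}=r$.

Let $\om$ be a stationary solution and let $E$ be the event of Proposition \ref{tube}. Since $E$ is
independent of $\om(0)$, Propositions \ref{tube} and \ref{support} give
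\begin{equation}\label{prob}
\PP\big(\{\om(0)\in\mathcal O\}\cap E\big)\geq c(h)\,e^{-C_1\lambda^2T}.
\end{equation}
In Steps 2 and 3 we fix a realization in this event.
\smallskip

\noindent\textbf{Step 2: Two converging trajectories.}
By \eqref{tubeest}, $\|\nabla u\|_\infty\leq\lambda_+$ on $[0,T]$. On $Q$ we have
\[
u=\lambda(-y_1,y_2)+g,\qquad |\nabla g|\leq\eta\lambda,\qquad |g|<\lambda d .
\]
So $u$ points strictly into $Q$ on the sides $|y_1|=d$, and strictly out of $Q$ on the sides
$|y_2|=d$.

Fix $a\in(-d,d)$. For $b\in[-d,d]$, follow the trajectory of $u$ that starts at $(a,b)$, and stop it
at time $T$ or as soon as $|y_2|=d$. The final value of $y_2$ is continuous in $b$ by transversality,
and it equals $\pm d$ for $b=\pm d$. It therefore vanishes for some $b$. The corresponding trajectory
stays in $Q$ on $[0,T]$.

Let $X$ and $X'$ be such trajectories for $a=\pi/(2\sqrt2M)$ and $a=-\pi/(2\sqrt2M)$. The sine in
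$\om^*$ equals $1$ at $X(0)$ and $-1$ at $X'(0)$. Let $(v_1,v_2)$ be the coordinates of $X-X'$. Then
\[
\big|(v_1'+\lambda v_1,\ v_2'-\lambda v_2)\big|\leq\eta\lambda\,|(v_1,v_2)| ,
\]
and it follows that $v_2^2-v_1^2$ is nondecreasing. Since $v_2(T)=0$, we get $|v_2|\leq|v_1|$ on
$[0,T]$. In turn, this gives $(v_1^2)'\leq-2\lambda_-v_1^2$. Hence
\begin{equation}\label{contract}
|X(t)-X'(t)|\leq\frac{\pi}{M}\,e^{-\lambda_-t},\qquad 0\leq t\leq T .
\end{equation}

\noindent\textbf{Step 3: The increment at time $T$.}
By \eqref{control}, the function $\rho=\om-Y_0$ solves \eqref{transp} with
\[
f=(\gamma+\nu)\lambda\bom-u\cdot\nabla Y_0-\gamma Y_0+\nu\Delta Y_0 ,
\]
and $\|\nabla f\|_\infty\leq C\lambda$ by \eqref{tubeest}. Let $B$ be a planar Brownian motion on an
auxiliary probability space, with expectation $\tilde\EE$. Let $\Gamma$ solve
\[
d\Gamma(s)=-u(T-s,\Gamma(s))\,ds+\sqrt{2\nu}\,dB(s),\qquad \Gamma(0)=X(T).
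\]
The Feynman--Kac formula and Gronwall's lemma give
\begin{gather*}
e^{\gamma T}\rho(T,X(T))=\tilde\EE\Big[\om(0,\Gamma(T))
+\int_0^Te^{\gamma t}f\big(t,\Gamma(T-t)\big)\,dt\Big],\\
\tilde\EE\,|\Gamma(T-t)-X(t)|\leq C\sqrt{\nu T}\,e^{\lambda_+(T-t)} .
\end{gather*}
Since $\lambda_+\geq1+\gamma$, we deduce that
\[
\Big|e^{\gamma T}\rho(T,X(T))-\om^*(X(0))-\int_0^Te^{\gamma t}f(t,X(t))\,dt\Big|
\leq\tfrac18M^{-1/2}+C(\lambda,M)\sqrt{\nu T}\,e^{\lambda_+T}.
\]
The same holds for $X'$. If $\nu\leq r^\kappa$, then
\[
\sqrt{\nu T}\,e^{\lambda_+T}\leq\sqrt T\,r^{\kappa/2-\lambda_+/\lambda_-},
\]
which tends to $0$ with $r$ by the choice of $\eta$.

Now subtract the estimates for $X$ and $X'$. By \eqref{contract} and $\lambda_-\geq1+\gamma$, the
terms coming from $\lambda\bom$, from $f$ and from $Y_0(T)$ contribute at most $C\lambda/M$. Hence
\[
e^{\gamma T}\big[\om(T,X(T))-\om(T,X'(T))\big]\geq2M^{-1/2}-\frac{C\lambda}{M}-\frac14M^{-1/2}-o(1).
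\]
The constant $C$ does not depend on $M$, and $o(1)$ is deterministic and uniform in
$\nu\leq r^\kappa$. If $M$ was chosen large enough in Step 1, then for all small $r$
\begin{equation}\label{contrast}
\om(T,X(T))-\om(T,X'(T))\geq M^{-1/2}e^{-\gamma T},\qquad |X(T)-X'(T)|\leq r/2 .
\end{equation}

\noindent\textbf{Step 4: Conclusion.}
Define $\varrho$ by $2C_1\lambda\varrho^\beta=\frac12M^{-1/2}e^{-\gamma T}$. Since
$\gamma/\beta=4\lambda$, we have $\varrho=c(h)e^{-4\lambda T}$, which is less than $r/4$ for small
$r$. Let $x$ and $x'$ be within $\varrho$ of $X(T)$ and $X'(T)$ respectively. By \eqref{tubeest} and
\eqref{contrast}, we have $|x-x'|\leq r$ and, for small $r$,
\[
\om(T,x)-\om(T,x')\geq\tfrac12M^{-1/2}r^{\gamma/\lambda_-}\geq r^h .
\]
The random pair $(x,x+\ell)$ falls in the product of these two discs with probability
$\varrho^4/(4\pi r^2)\geq c\varrho^4$. Now $\om(T)$ has law $\mu_\nu$, and
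$T\leq2\lambda^{-1}\log(1/r)$. Thus \eqref{prob} gives
\[
\PP\big(I_r^\nu\geq r^h\big)\geq c(h)\,e^{-(C_1\lambda^2+16\lambda)T}\geq c(h)\,r^{2C_1\lambda+32}.
\]
The exponent is at most $C/h$. For $r\leq r_h$, the factor $c(h)$ is absorbed by increasing $C$ by
one. This proves \eqref{tail}. \hfill$\Box$

\end{document}
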